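# The chromatic number of stable Kneser graphs and hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two conjectured extensions of Schrijver's theorem. We prove Meunier's conjecture that the $s$-stable Kneser graph has chromatic number $n-s(k-1)$ for all $s\ge2$ and $n\ge sk$. We disprove the conjecture of Ziegler and of Alon, Drewnowski and Łuczak on $r$-stable Kneser hypergraphs. We also show that their formula is never wrong by more than one, and that for prime powers $r$ it becomes exact when a single gap may have length $r-1$.

## 1. Introduction

Matoušek and Ziegler [MZ] compared the topological lower bounds for the chromatic number. Their separating example is the family of Schrijver graphs, and their first concluding remark proposes Kneser hypergraphs for further research. We study how Schrijver's theorem extends to sparser graphs and to hypergraphs.

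For a set family $\mathcal F$, the hypergraph $\mathrm{KG}^r(\mathcal F)$ has vertex set $\mathcal F$, and its edges are the $r$-tuples of pairwise disjoint sets. A colouring is proper if no edge is monochromatic. Let $\mathcal S(n,k;s,g)$ consist of the sets $\{a_1<\dots<a_k\}\subseteq[n]$ with
$$a_{j+1}-a_j\ge s\quad(1\le j<k),\qquad a_1+n-a_k\ge g .$$
For $g=s$ these are the *$s$-stable* sets, and for $g=1$ the *almost $s$-stable* sets. Write $\chi_r(n,k;s,g)$ for the chromatic number of $\mathrm{KG}^r(\mathcal S(n,k;s,g))$. Colouring by $\lceil a_1/(r-1)\rceil$ gives
$$\chi_r(n,k;s,g)\le\Big\lceil\frac{n-s(k-1)}{r-1}\Big\rceil. \tag{1}$$

For $n\ge rk$, Alon, Frankl and Lovász [AFL] proved that the hypergraph of all $k$-sets has chromatic number
$$\chi^*=\Big\lceil\frac{n-r(k-1)}{r-1}\Big\rceil .$$
Schrijver [S] proved that for $r=2$ the $2$-stable sets already need this many colours.

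**Ziegler's conjecture** ([Z]; also [ADŁ]). For $n\ge rk$, $\chi_r(n,k;r,r)=\chi^*$.

**Meunier's conjecture for graphs** [M]. For $s\ge 2$ and $n\ge sk$, $\chi_2(n,k;s,s)=n-s(k-1)$.

### Previous results

Ziegler's conjecture was known when $r$ is a power of two [ADŁ]. Frick [F] showed that the $s$-stable sets need $\chi^*$ colours when $s=2$, when $s=3$ and $r\ge5$ with $r\ne6,12$, and when $r>6s-6$ is a prime power. Jafari [Ja] treated almost $s$-stable sets when $r$ is a power of two dividing $s$. See [D] for a recent account.

Meunier's conjecture was known in these cases:

- $n\le sk+1$ [M];
- $s$ even (Chen [C]);
- $s\ge4$ and $n\ge2s(k-1)+2$ (Jonsson [Jo]);
- $k=2$ (Daneshpajouh, Meunier and Mizrahi [DMM]);
- $s=3$, with $k=3$ or $n\ge k^3+3k^2$ (Chen, Parker and Zerbib [CPZ]).

For $s=3$, Daneshpajouh and Osztényi [DO] proved a lower bound one below the conjectured value.

### New results

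**Theorem 1.** For all $s\ge2$, $k\ge1$ and $n\ge sk$, we have $\chi_2(n,k;s,s)=n-s(k-1)$.

**Theorem 2.**

(a) If $r$ is a prime power, $s\ge r$ and $n\ge s(k-1)+r$, then
$$\chi_r(n,k;s,r-1)=\Big\lceil\frac{n-s(k-1)}{r-1}\Big\rceil.$$

(b) Let $r\ge2$ be arbitrary, let $q>1$ be a prime power dividing $r$, and put $\delta=2r/q-1$. Then $\chi_r(n,k;r,r-\delta)=\chi^*$ for all $n\ge rk$.

(c) For all $r\ge 2$ and $n\ge rk$, we have $\chi_r(n,k;r,r)\in\{\chi^*-1,\chi^*\}$. The value is $\chi^*$ if the remainder of $n-rk$ modulo $r-1$ is at least $\delta$.

In particular, the almost $r$-stable sets need $\chi^*$ colours for every $r$. For prime powers $r$, the $s$-stable sets need $\chi^*$ colours for every $s<r$.

**Theorem 3.**

(a) Ziegler's conjecture is false. For every $k\ge22$, we have $\chi_3(3k+6,k;3,3)=4$, whereas $\chi^*=5$.

(b) For $r=3$, the conjectured formula holds whenever $6\nmid n-3k$.

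Thus the gap $r-1$ in Theorem 2(a) and the error one in Theorem 2(c) cannot be improved in general. We do not decide between $\chi^*-1$ and $\chi^*$ for all remaining parameters.

Section 2 gives the counterexample. Section 3 converts colourings into continuous maps on spaces of step functions. Section 4 proves Theorem 2 by shelling a complex built from bubble sort. Sections 5 and 6 prove Theorems 1 and 3(b).

## 2. The counterexample

Let $k\ge22$, $N=k+2$ and $n=3N$. Choose disjoint blocks $B_1,\dots,B_6\subset\mathbb Z_n$ in cyclic order, each consisting of four consecutive multiples of $3$. Put $M_j=B_j\cup B_{j+3}$ for $j=1,2,3$.

Colour a $3$-stable $k$-set $A$ by the least $j$ with $|A\cap M_j|\ge3$. If there is no such $j$, use colour $4$. Since $|M_j|=8$, none of the first three colours contains three disjoint sets.

Suppose that three players own pairwise disjoint sets of colour $4$. Exactly six points have no owner; call them *holes*. Each $M_j$ contains at least two holes. Hence all holes lie in the blocks, and **each player owns exactly two points of each $M_j$**.

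The points $3y+1$ and $3y+2$ are owned by two different players. Let $o_y$ be the third player. If $3y$ is not a hole, stability forces its owner to equal both $o_{y-1}$ and $o_y$. So the holes cut the cycle into six arcs, and $o_y$ is constant on each arc. Call this player the *label* of the arc.

An arc containing $m$ pairs $\{3y+1,3y+2\}$ gives $m-1$ points to its label and $m$ points to each other player. Every player owns $N-2$ points, so every player labels exactly two arcs.

A block without a hole would be owned by one player. Thus each block has exactly one hole. The labels on the two sides of that hole differ, since otherwise one player would own three points of the block.

The labels therefore form a cyclic word of length six, with each letter used twice and no two neighbours equal. Some letter occupies opposite positions. Otherwise each letter would occupy two positions of the same parity, which is impossible because there are three odd positions.

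Two opposite arcs are incident with only four holes, and the other two holes lie in opposite blocks. So the player labelling these arcs owns no point of some $M_j$, a contradiction.

The colouring is proper. The matching lower bound in Theorem 3(a) follows from Theorem 2(c). ∎

## 3. From colourings to continuous maps

All step functions are right-continuous and have finitely many jumps in each bounded interval. They play the same role here as in necklace splitting.

Fix $s$, a family $\mathcal F$ of $k$-subsets of $[n]$, and a colouring $\operatorname{col}:\mathcal F\to[t]$. Put $I_y=[(y-1)/n,y/n)$. For a step function $\psi:[0,1)\to\mathbb Z_s$, define
$$m_y(\psi)=n\,\big|\{x\in I_y:\psi(x)\equiv y \pmod s\}\big|,\qquad
w_A(\psi)=\max\Big(0,\ \min_{y\in A}m_y(\psi)-\tfrac12\Big).$$
Call $\psi$ *admissible* if $w_A(\psi)>0$ for some $A\in\mathcal F$. In that case define the probability vector
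$$p(\psi)=\frac{\sum_{A\in\mathcal F} w_A(\psi)\,\mathbf e_{\operatorname{col}(A)}}{\sum_{A\in\mathcal F} w_A(\psi)}\in\mathbb R^t .$$
The map $p$ is continuous for convergence in measure. For an integer-valued function, $p$ is applied to its reduction modulo $s$ on $[0,1)$.

If $\psi$ and $\psi'$ differ everywhere, then $m_y(\psi)+m_y(\psi')\le1$. So sets of positive weight for $\psi$ and for $\psi'$ are disjoint. This gives the following property.

> **(D)** If the colouring is proper for $\mathrm{KG}^r(\mathcal F)$, and $\psi_1,\dots,\psi_r$ are admissible and pairwise different at every point, then the supports of $p(\psi_1),\dots,p(\psi_r)$ have no common element.

**Lemma 4.** Let $\varphi:[0,1)\to\{1,\dots,n-s(k-1)\}$ be nondecreasing, with $\max\varphi-\min\varphi\le n-s(k-1)-g$. Then $\varphi$ is admissible for $\mathcal S(n,k;s,g)$.

*Proof.* For $0\le j<k$, let $y_j$ be the least $y\in[n]$ such that $\varphi\le y-sj$ on $I_y$. It exists because $y=n$ qualifies. By minimality, or by $\varphi\ge1$ when $y_j=1$, we have $\varphi=y_j-sj$ throughout $I_{y_j}$. Thus $m_{y_j}(\varphi)=1$.

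The $y_j$ are nondecreasing in $j$. Since $\varphi$ is nondecreasing, $y_{j+1}-y_j\ge s$. Finally,
$$y_{k-1}-y_0\le s(k-1)+\max\varphi-\min\varphi\le n-g.\qquad∎$$

For $a,b\in\mathbb Z_3$, let $[b-a]\in\{0,1,2\}$ be the forward distance from $a$ to $b$. The *variation* of a $\mathbb Z_3$-valued step function is the sum of the forward distances of its jumps. Lifting to a nondecreasing function that starts in $\{1,2,3\}$, we get from Lemma 4:

> **(V)** If $n=3k+h$, every $\psi:[0,1)\to\mathbb Z_3$ of variation at most $h$ is admissible for the $3$-stable $k$-sets.

## 4. A shellable complex, and the proof of Theorem 2

An *order* is a bijection $\mu:[r]\to[r]$, where $\mu(i)$ is the place of player $i$. We also view it as a list of players. Write $u\to\mu$ if $\mu(i)\ge u(i)-1$ for all $i$.

For $h\ge1$, let $K(r,h)$ be the simplicial complex with vertices $(\mu,e)$, where $0\le e<h$ is the *level*. Its facets are the sets $\{(\mu_e,e):0\le e<h\}$ with
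$$\mu_0\to\mu_1\to\dots\to\mu_{h-1}\to\mu_0 .$$
The group $S_r$ acts by renaming the players.

**Proposition 5.** The complex $K(r,h)$ is shellable, and hence $(h-2)$-connected.

The relation $u\to\mu$ says that $\mu$ arises from $u$ by a *pass*. In a pass we scan $u$ from left to right while holding one player. At each step we write down either the held player or the next player, and hold the other. At the end we write down the held player.

For an order $\pi$, let $B_\pi(u)$ be the result of always writing down the $\pi$-earlier candidate. This is one pass of bubble sort. The held player is then always the $\pi$-last player seen so far.

**Lemma 6.** If $\mu=B_w(u)$ and $w=B_\pi(\mu)$, then $\mu=B_\pi(u)$.

*Proof.* Suppose a step of the first pass writes $y$ and holds $x$. Then $x$ follows $y$ in $\mu$, and $x$ is $w$-later than all its predecessors in $\mu$.

When the second pass reaches $x$, it holds the $\pi$-last of these predecessors, say $z$. Since $x$ is $w$-later than $z$, this step writes $z$. Thus $\pi(x)>\pi(z)\ge\pi(y)$. So every choice in the first pass agrees with $\pi$. ∎

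**Lemma 7.** Suppose $u\to\sigma\to w$, and all three orders fix the players $1,\dots,i-1$. Suppose also that $\sigma(i)=a>i$ and $u(i)\le a$. Then there is an order $\sigma'$ fixing these players, with $u\to\sigma'\to w$ and $\sigma'(i)<a$.

*Proof.* Delete the fixed players, so that $i=1$. Player $j$ may use the places in the window
$$[\max(1,u(j)-1),\ \min(r,w(j)+1)].$$
Truncate the window of player $1$ at $a-1$. It remains nonempty.

If there is no system of distinct representatives, Hall's theorem gives an interval $[p,q]$ containing more than $q-p+1$ windows. Since $\sigma$ represents all the untruncated windows, $[p,q]$ contains the window of player $1$. Moreover, each place of $[p,q]$ is occupied in $\sigma$ by another player whose window lies in $[p,q]$. Thus $q=a-1$.

If $p\ge2$, these players and player $1$ are $a-p+1$ players with $u$-places in $[p+1,a]$. If $p=1$, there are $a-1$ players with $w$-places at most $a-2$. Both are impossible. ∎

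*Proof of Proposition 5.* We may assume $h\ge2$. We order the facets and choose a subset $R(F)$ of each facet $F$ so that:

1. for every $v\in R(F)$, the face $F\setminus\{v\}$ lies in an earlier facet;
2. for every face $G$, at most one facet $F$ satisfies $R(F)\subseteq G\subseteq F$.

This is a shelling. By (1), the first facet $F$ containing $G$ has $R(F)\subseteq G$. By (2), the new faces of each facet $F$ are then exactly those containing $R(F)$.

**Definition of the order.** The *type* of $\mu\ne\mathrm{id}$ is $(i,a)$, where $i$ is the least player not fixed and $a=\mu(i)$. Rank the vertices with $\mu\ne\mathrm{id}$ as follows. Smaller $i$ is worse. For equal $i$, larger $a$ is worse. For equal types, smaller level is worse. Break the remaining ties arbitrarily.

The all-identity facet comes first and has $R=\emptyset$. Let $F$ be any other facet, with worst vertex $(\sigma,e_0)$ of type $(i,a)$. Every order in $F$ fixes $1,\dots,i-1$ and gives player $i$ a place at most $a$.

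Read subscripts modulo $h$. For $e\ne e_0,e_0-1$, put $\pi_e=\mu_{e+1}$. Let $\pi_{e_0-1}$ be $\sigma$ with the players in places $a-1$ and $a$ exchanged. Let $R(F)$ consist of the worst vertex and all $(\mu_e,e)$ with
$$e\ne e_0\quad\text{and}\quad\mu_e\ne B_{\pi_e}(\mu_{e-1}).$$

Facets with a less bad worst vertex come earlier. For two facets with the same worst vertex, find the first level $e$ in the sequence $e_0-1,e_0-2,\dots$ at which they differ. They have the same $\pi_e$. Compare their lists at that level lexicographically with respect to $\pi_e$.

**Proof of (1).** For the worst vertex, use Lemma 7.

For another vertex $(\mu_e,e)\in R(F)$, let $p$ be the first place at which $\mu_e$ and $B_{\pi_e}(\mu_{e-1})$ differ. Then $p\ge i$. Let $y$ and $x$ be their respective entries there. We have
$$\pi_e(x)<\pi_e(y),\qquad \mu_{e-1}(x)\le p+1,\qquad \mu_e(x)>p.$$
Exchange $x$ and $y$ in $\mu_e$ to obtain $\mu'$. Then $\mu_{e-1}\to\mu'$.

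Put $w=\mu_{e+1}$. If $w(x)<w(y)$, then
$$\mu'(y)=\mu_e(x)\le w(x)+1\le w(y). \tag{2}$$
Otherwise $e=e_0-1$, $x=i$ and $w(y)=a-1$, so $\mu'(y)\le a=w(y)+1$. In both cases $\mu'\to w$, and we have a new facet.

We check that its worst vertex is unchanged. This is clear unless $y=i$. If $y=i$ and $e=e_0-1$, then $w(x)\le a-2$, so $\mu'(i)<a$. If $y=i$ and $e\ne e_0-1$, then (2) gives $\mu'(i)\le w(i)\le a$. Equality forces the next level to have type $(i,a)$. That level then exceeds $e_0$, and so does $e$.

The new facet is lexicographically smaller, so it is earlier.

**Proof of (2).** Let $R(F)\subseteq G\subseteq F$. If $G$ has only identity vertices, then $F$ is the all-identity facet. Otherwise $G$ determines the worst vertex of $F$.

Consider a maximal cyclic run $e+1,\dots,e+m$ of levels missing from $G$. The face $G$ determines $\mu_e$ and $\pi=\pi_{e+m}$. Lemma 6 and downward induction on $l$ give
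$$\mu_{e+l}=B_\pi(\mu_{e+l-1})\qquad(1\le l\le m).$$
So $G$ determines $F$. ∎

**Step functions from $K(r,h)$.** Given a point $\sum_e t_e(\mu_e,e)$, cut $[0,1)$ into consecutive intervals of lengths $t_0,\dots,t_{h-1}$. On the interval with index $e$, put
$$\varphi_i=\mu_e(i)+e. \tag{3}$$
Extend by $\varphi_i(x+1)=\varphi_i(x)+h$. Each $\varphi_i$ is nondecreasing on $\mathbb R$, and at every point the $r$ values are consecutive integers. The construction is continuous and equivariant.

*Proof of Theorem 2(a).* Put $h=n-s(k-1)-r+1\ge1$, and take a proper $t$-colouring. On $[0,1)$, each $\varphi_i$ takes values in $[1,h+r-1]$ and increases by at most $h$. So Lemma 4 applies with $g=r-1$.

Since $s\ge r$, the $\varphi_i$ are pointwise distinct modulo $s$. By (D), the vectors $p(\varphi_i)$ are not all equal. Subtracting their mean and normalising gives an equivariant map
$$K(r,h)\longrightarrow S(W^{\oplus(t-1)}),\qquad W=\Big\{z\in\mathbb R^r:\sum z_i=0\Big\}.$$

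Let an elementary abelian group of order $r$ act regularly on the players. It has no fixed point on this sphere. By the theorem of Özaydin and Volovikov [V], for such a group there is no equivariant map from a $d$-connected complex to a fixed-point-free representation sphere of dimension at most $d$. Proposition 5 gives $(r-1)(t-1)\ge h$, that is, $(r-1)t\ge n-s(k-1)$. This matches (1). ∎

*Proof of Theorem 2(b).* We use the product argument of [AFL, ADŁ]. Call $(r,\delta)$, where $0\le\delta<r$, *good* if the following holds for all $k,t\ge1$ and $n\ge r(k-1)+(r-1)t+1$: every $t$-colouring of $\mathcal S(n,k;r,r-\delta)$ has $r$ disjoint sets of one colour.

Suppose $(r_1,\delta_1)$ and $(r_2,\delta_2)$ are good. We claim that $(r_1r_2,\ r_1\delta_2+\delta_1)$ is good. Put $k_1=r_2(k-1)+(r_2-1)t+1$, and take $Y\in\mathcal S(n,k_1;r_1,r_1-\delta_1)$.

A subset of $Y$ whose index set lies in $\mathcal S(k_1,k;r_2,r_2-\delta_2)$ has ordinary gaps at least $r_1r_2$. Its wrap-around gap is at least $r_1(r_2-\delta_2)-\delta_1$. So $Y$ contains $r_2$ disjoint sets of one colour; give $Y$ that colour. Since
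$$r_1(k_1-1)+(r_1-1)t+1=r_1r_2(k-1)+(r_1r_2-1)t+1,$$
there are $r_1$ disjoint sets $Y$ of one colour. This proves the claim.

By (a), $(q,1)$ is good. If $r>q$, then $(r/q,\ r/q-1)$ is good by induction on $r$. So $(r,2r/q-1)$ is good. ∎

*Proof of Theorem 2(c).* Put $h=n-rk$, so that $\chi^*=\lfloor h/(r-1)\rfloor+2$. Note that $\delta\le r-1$. If $h<\delta$, then $\chi^*=2$, and the hypergraph has an edge. Otherwise
$$\mathcal S(n-\delta,k;r,r-\delta)\subseteq\mathcal S(n,k;r,r),$$
and (b) gives the lower bound $\lfloor(h-\delta)/(r-1)\rfloor+2$. ∎

## 5. Stable Kneser graphs

### 5.1 Reduction to $s=3$

**Lemma 8.** If Theorem 1 holds for $s_1$ and for $s_2$, then it holds for $s=s_1+s_2$.

*Proof.* The case $k=1$ is trivial, so let $k\ge2$. Call $Y\subseteq\mathbb Z_n$ *$a$-light* if any $s$ consecutive points contain at most $a$ points of $Y$.

If $Y$ is $s_i$-light, every subset that is $s_i$-stable in the cyclic order of $Y$ is $s$-stable in $\mathbb Z_n$. So, if $|Y|\ge s_ik$, the $s$-stable $k$-subsets of $Y$ use at least $|Y|-s_i(k-1)$ colours in any proper colouring.

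Put $d=\gcd(n,s)$, $n'=n/d$ and $s'=s/d$. Each coset of $d\mathbb Z_n$ is $s'$-light. A progression with difference $s$ and $l\le n'$ terms is $\lceil ls/n\rceil$-light. Indeed, the arcs of length $s$ starting at its terms lie end to end, so they cover each point at most $\lceil ls/n\rceil$ times.

Write $s_1=bs'+e$ with $0\le e<s'$. If $e=0$, split the cosets into an $s_1$-light set and an $s_2$-light set. Their subsets use disjoint sets of colours, and the bound follows.

If $e>0$, put
$$l_1=\lfloor en'/s'\rfloor,\qquad l_2=\lfloor(s'-e)n'/s'\rfloor=n'-1-l_1 .$$
Both are at least $k$. Index one coset by $\mathbb Z_{n'}$ in steps of $s$, and in it consider
$$P_j=[j,\ j+l_1-1],\qquad Q_j=[j+l_1+1,\ j+n'-1].$$
Let $Y_j$ be $P_j$ together with $b$ fixed other cosets. Let $Y_j'$ be $Q_j$ together with the remaining $d-b-1$ cosets. These sets are $s_1$-light and $s_2$-light respectively. Their sizes $\lfloor s_in/s\rfloor\ge s_ik$ add up to $n-1$.

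Suppose there is a proper colouring with $n-1-s(k-1)$ colours. Let $C_j$ and $C_j'$ be the sets of colours used inside $Y_j$ and $Y_j'$. Both $Y_j$ and $Y_{j+1}$ are disjoint from $Y_j'$. The lower bounds above force both $C_j$ and $C_{j+1}$ to be the complement of $C_j'$. Hence $C_j$ and $C_j'$ do not depend on $j$.

But a $k$-term progression in the chosen coset is $s$-stable, and it lies in some $P_j$ and in some $Q_{j'}$. Its colour belongs to both sets, a contradiction. ∎

By Schrijver's theorem and Lemma 8, it remains to treat $s=3$. Write $n=3k+h$. We must show that a proper colouring uses $t\ge h+3$ colours. For $h=0$ the graph is a triangle.

### 5.2 The case of even $h\ge2$

Consider pairs $\varphi=(\varphi_1,\varphi_2)$ of nondecreasing integer step functions on $\mathbb R$ with
$$|\varphi_1-\varphi_2|=1,\qquad\varphi_i(x+1)=\varphi_i(x)+h.$$
Both entries are admissible by (V). Put
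$$f(\varphi)=p(\varphi_1)-p(\varphi_2),\qquad \nu\varphi=(\varphi_2,\varphi_1),\qquad R\varphi=(\varphi_2+1,\varphi_1+1).$$

Modulo $3$, each of $\varphi_1,\varphi_2+1$ differs everywhere from each of $\varphi_2,\varphi_1+1$. By (D), the segment from $f(\varphi)$ to $f(R\varphi)$ avoids $0$. Therefore
$$F(\varphi,j+\theta)=(1-\theta)f(R^j\varphi)+\theta f(R^{j+1}\varphi)\qquad(j\in\mathbb Z,\ 0\le\theta\le1)$$
is a nonzero vector in the sum-zero hyperplane of $\mathbb R^t$. Since $R^3\varphi=\nu\varphi+3$, we have for all real $\theta$
$$F(R\varphi,\theta)=F(\varphi,\theta+1),\qquad F(\varphi,\theta+3)=F(\nu\varphi,\theta)=-F(\varphi,\theta).$$

The complex $K(2,h)$ is the sphere $\{z\in\mathbb R^h:\sum_e|z_e|=1\}$, where the sign of $z_e$ records $\mu_e$. Let $\varphi^z$ be the pair (3), and put $Tz=(z_1,\dots,z_{h-1},z_0)$. Then
$$\varphi^{-z}=\nu\varphi^z,\qquad \varphi^z(\,\cdot+|z_0|)=\varphi^{Tz}+1=R\varphi^{-Tz}.$$
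For $0\le\lambda\le1$, define
$$\Phi(z,\lambda,\theta)=F\big(\varphi^z(\,\cdot+\lambda|z_0|),\ \theta-\lambda\big).$$
This map is odd in $z$, changes sign when $\theta$ increases by $3$, and satisfies $\Phi(z,1,\theta)=\Phi(-Tz,0,\theta)$.

Let $V$ be the rank-$h$ vector bundle over a circle with monodromy $-T$. It is nonorientable, because $\det(-T)=-1$. The map $\Phi$ induces
$$\mathbb P(V)\times(\mathbb R/3\mathbb Z)\longrightarrow\mathbb{RP}^{t-2}.$$
In mod $2$ cohomology, the generator of the target pulls back to $w+\zeta$. Here $w$ is the tautological class of $\mathbb P(V)$, and $\zeta$ generates $H^1(\mathbb R/3\mathbb Z)$.

The projective bundle formula gives $w^h=w_1(V)w^{h-1}\ne0$ and $w^{h+1}=0$. Since $h$ is even,
$$(w+\zeta)^{h+1}=(h+1)w^h\zeta\ne0 .$$
Hence $t-2\ge h+1$. ∎

## 6. Three players

In this section, cohomology has coefficients in $\mathbb F_3$. A space is *$d$-acyclic* if it is nonempty and its reduced cohomology vanishes through degree $d$.

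Index the players by $\mathbb Z_3$, and let $\Sigma$ be the set of the six bijections $\mathbb Z_3\to\mathbb Z_3$. The group $\Gamma=\langle\gamma\rangle\cong\mathbb Z_3$ acts by $(\gamma\sigma)(i)=\sigma(i+1)$.

For $h\ge1$, consider step functions $\sigma:\mathbb R\to\Sigma$ with $\sigma(x+1)=\sigma(x)+h$. Let $D_i$ be the variation of the $i$-th coordinate over one period. Then $D_i\equiv h\pmod3$. Let $X_h$ be the space of these functions with $D_i\le h$ for all $i$.

Write $H^*(B\Gamma)=\Lambda(\xi)\otimes\mathbb F_3[u]$, with $\deg\xi=1$ and $\deg u=2$. Let $\alpha_j$ be the monomial of degree $j$.

**Proposition 9.** If $6\nmid h$, then $\alpha_h\ne0$ in the Borel cohomology $H^h_\Gamma(X_h)$.

This finishes both remaining theorems. Let $n=3k+h$. By (V), a $t$-colouring assigns to each point of $X_h$ three probability vectors, one for each player, continuously and equivariantly.

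*Proof of Theorem 1 for $s=3$ and odd $h$.* For a proper graph colouring, the three supports are pairwise disjoint by (D). Such triples form a free $\Gamma$-polyhedron of dimension $t-3$. Hence $h\le t-3$. ∎

*Proof of Theorem 3(b).* For a proper hypergraph colouring, the three vectors are not all equal. As in Section 4, we get an equivariant map to a free $\Gamma$-sphere of dimension $2t-3$. Hence $t\ge(h+3)/2$, which matches (1). ∎

To prove Proposition 9, we compute the cohomology of $X_h$ in low degrees. We then use the circle action given by translation.

### 6.1 Loop spaces of finite metric spaces

Let $\Omega$ be a finite set with an integer-valued metric $d$, not necessarily symmetric, and let $\kappa$ be an isometry. Let $L$ be the space of step functions $\sigma:\mathbb R\to\Omega$ with $\sigma(x+1)=\kappa\sigma(x)$.

Recording the successive values on $[0,1)$ and their durations identifies $L$ with the realisation of the simplicial set of all sequences $(\sigma_0,\dots,\sigma_q)$ in $\Omega$. In particular, $L$ is contractible. The *length* of a sequence is
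$$d(\sigma_0,\sigma_1)+\dots+d(\sigma_{q-1},\sigma_q)+d(\sigma_q,\kappa\sigma_0),$$
and the last term is its *closing length*.

The loops of length at most $w$ form a finite subcomplex $L(w)$, whose topology is that of convergence in measure. Translations act continuously on each $L(w)$, and hence on $L$.

Filter $\mathrm{Gr}_w=C^*(L(w),L(w-1))$ by closing length. Deleting an end term while preserving total length strictly increases the closing length. So the graded pieces are sums of complexes
$$M\big(\sigma,\tau;\ w-d(\tau,\kappa\sigma)\big).$$
Here $M(\sigma,\tau;l)$ has as basis the sequences from $\sigma$ to $\tau$ with distinct consecutive terms and path length $l$. Its coboundary inserts an interior term without changing the length. These are the magnitude cochain complexes, as in [HW].

If $\Omega$ is a cyclic group and $d$ is invariant, they are dual to graded summands of the reduced bar complex of an algebra $A$. The algebra has basis $e_a$ of weight $d(0,a)$. Its product is $e_ae_b=e_{a+b}$ when the weights add, and $0$ otherwise.

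We use Tate's resolution [T]. For a graded complete intersection $A$, the space $\operatorname{Tor}^A(\mathbb F_3,\mathbb F_3)$ is an exterior algebra tensored with a divided power algebra. There is one degree-one generator for each variable and one degree-two generator for each relation, with the corresponding weights.

**Lemma 10 (one player).** Take $\Omega=\mathbb Z_3$ with the forward distance, and let $\kappa$ add $h$. The reduced cohomology of $Z=L(h)$ is concentrated in degree
$$N=\begin{cases}2\lfloor h/3\rfloor+1,&3\nmid h,\\ 2h/3,&3\mid h.\end{cases}$$

*Proof.* Here $A=\mathbb F_3[f]/(f^3)$. Its Tor groups have (degree, weight) equal to $(2j,3j)$ or $(2j+1,3j+1)$. Closing lengths are at most $2$.

Thus $\mathrm{Gr}_{3j}$ has cohomology only in degrees $2j-1$ and $2j$. The complexes $\mathrm{Gr}_{3j+1}$ and $\mathrm{Gr}_{3j+2}$ have cohomology only in degrees $2j$ and $2j+1$. All loop lengths are congruent to $h$ modulo $3$. So $H^q(Z)=0$ for $q>N$, and $H^q(L,Z)=0$ for $q\le N$. ∎

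**Lemma 11 (two players).** Give $\Sigma$ the sum of the forward distances of two fixed players. Then $H^q(\mathrm{Gr}_w)=0$ for $w>2q+4$.

*Proof.* List the positions of the two players as
$$(0,1),\ (0,2),\ (1,2),\ (1,0),\ (2,0),\ (2,1).$$
This identifies $\Sigma$ with $\mathbb Z_6$, with invariant distances $0,1,2,3,4,2$. So $A=\mathbb F_3[f,b]/(fb,\ f^4-b^2)$, where $f=e_1$ and $b=e_5$.

The generators of Tor have (degree, weight) equal to $(1,1),(1,2),(2,3),(2,4)$. Thus weight is at most twice degree. Closing lengths are at most $4$. ∎

**Lemma 12 (three players).** Give $\Sigma$ the metric $d(\sigma,\tau)=\frac13\sum_i[\tau(i)-\sigma(i)]$, and let $\kappa$ be any isometry. If $w\ge3$, then $H^q(\mathrm{Gr}_w)=0$ for $q\le w-2$.

*Proof.* We have $d(\sigma,\sigma-1)=2$, and all other nonzero distances are $1$. Call a step of length $1$ an *arrow*. Four arrows leave each point, and each step of length $2$ has four subdivisions.

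Let $m(\sigma)$ exchange the values of two fixed players, so that $m$ is an involution. Call $\sigma\to m(\sigma)$ a *first arrow*, and $\sigma\to m(\sigma)-1$ a *second arrow*. A first arrow followed by a second arrow is a *preferred pair*; it subdivides a step of length $2$. No arrow is of both kinds, so preferred pairs cannot overlap. An arrow path is *reduced* if it contains no preferred pair.

We claim that $M(\sigma,\tau;l)$ has cohomology only in degree $l$, with the reduced paths as a basis. This is an instance of Anick's argument for non-overlapping relations. Expand every long step into its preferred pair. Order the resulting arrow paths lexicographically, taking the first arrow at each point to be the largest.

The coboundary preserves or lowers the expansion. The graded piece of a fixed expansion has one basis element for each subset of its preferred pairs. If there is such a pair, subdividing the leftmost one exhibits the piece as the cone of an isomorphism. Only the reduced paths remain, which proves the claim.

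Closing lengths are at most $2$, so $H^q(\mathrm{Gr}_w)=0$ for $q<w-2$. Also, $H^{w-2}(\mathrm{Gr}_w)$ is the kernel of the connecting map from closing length $2$ to closing length $1$.

An element of its domain is a family $(z_\sigma)$, where $z_\sigma$ is a combination of reduced paths of length $w-2$ from $\sigma$ to $\kappa\sigma+1$. The connecting map comes from the two outer cofaces. So an element of the kernel satisfies, for every arrow $\sigma\to\sigma'$,
$$z_\sigma\cdot(\kappa\sigma+1\to\kappa\sigma'+1)=\pm(\sigma\to\sigma')\cdot z_{\sigma'} \tag{4}$$
in the cohomology of $M(\sigma,\kappa\sigma'+1;w-1)$. The dot denotes concatenation.

Fix $\sigma$. For at least two of the four choices of $\sigma'$, the appended arrow is not a first arrow and the prepended arrow is not a second arrow. For these choices, both sides of (4) are combinations of reduced paths.

Since $w-2\ge1$, every path occurring in $z_\sigma$ must then begin with $\sigma\to\sigma'$. This holds for two different $\sigma'$, so $z_\sigma=0$. ∎

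### 6.2 The cohomology of $X_h$

Now take $\Omega=\Sigma$, and let $\kappa$ add $h$. Put $E_i=\{D_i\le h\}\subset L$, so that $X=X_h=E_1\cap E_2\cap E_3$.

Projection to player $i$ is a homotopy equivalence $E_i\to Z$. To see this, choose for each value of $\sigma(i)$ one completion to a bijection. Replace $\sigma$ by that completion on $[0,\theta)$, as $\theta$ runs from $0$ to $1$.

Outside $E_i$ we have $D_i\ge h+3$. For a set $I$ of players, filter $C^*(L,\bigcup_{i\in I}E_i)$ by $\sum_{i\in I}D_i$. No $D_i$ increases on passing to a face, so each graded piece is a direct summand of the corresponding $\mathrm{Gr}_w$. Lemma 11 with $w\ge2h+6$, and Lemma 12 with $w\ge h+3$, give
$$H^q(L,E_i\cup E_j)=0\quad(q\le h),\qquad H^q(L,E_1\cup E_2\cup E_3)=0\quad(q\le h+1).$$

The Mayer–Vietoris sequence of cochain complexes
$$0\to C^*(L,E_1\cup E_2\cup E_3)\to\bigoplus_{i<j}C^*(L,E_i\cup E_j)\to\bigoplus_iC^*(L,E_i)\to C^*(L,X)\to0$$
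is exact. It therefore gives a $\Gamma$-equivariant isomorphism
$$H^q(L,X)\cong\bigoplus_iH^q(L,E_i)\qquad(q\le h-1). \tag{5}$$
By Lemma 10, these groups vanish except when $q=N+1$. They are free $\mathbb F_3[\Gamma]$-modules, because $\Gamma$ permutes the summands.

### 6.3 Proof of Proposition 9

Translation defines an action of a circle $\mathbb T$ on $(L,X)$. We take $\mathbb T=\mathbb R/3\mathbb Z$ if $3\nmid h$, and $\mathbb T=\mathbb R/\mathbb Z$ if $3\mid h$. Put $G=\Gamma\times\mathbb T$. Then
$$H_G^*(L)=H^*(BG)=\Lambda(\xi)\otimes\mathbb F_3[u,c].$$
Here $u$ and $c$ are the Chern classes of the standard characters of $\Gamma$ and $\mathbb T$.

Suppose that $\alpha_h=\xi^\varepsilon u^{\lfloor h/2\rfloor}$ vanishes in $H_\Gamma^h(X)$, where $\varepsilon\in\{0,1\}$. We derive a polynomial relation and then show that it has too many linear factors.

**Step 1: a polynomial relation.** The Gysin sequence gives $\alpha_h=cy$ in $H_G^h(X)$, for some $y\in H_G^{h-2}(X)$. Let $\partial y\in H_G^{h-1}(L,X)$ be its coboundary.

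If $N+1>h-1$, this group is zero by (5). Otherwise (5) shows that it is the image of the bottom-row term
$$H^{h-2-N}\big(BG;\ H^{N+1}(L,X)\big)$$
of the Serre spectral sequence. The coefficient module is free over $\mathbb F_3[\Gamma]$. So this row is concentrated in even degrees and is annihilated by $u$.

If $h\equiv2,3,4\pmod6$, then $h-2-N$ is odd, so $\partial y=0$. Put $\eta=0$ in these cases. If $h\equiv\pm1\pmod6$, then $u\,\partial y=0$; put $\eta=1$.

In all cases $u^\eta y$ comes from $H^*(BG)$. Hence there is a homogeneous polynomial $P(u,c)$, monic in $u$, with
$$\xi^\varepsilon P(u,c)=0\ \text{ in }H_G^*(X),\qquad \deg P=\lfloor h/2\rfloor+\eta. \tag{6}$$

**Step 2: fixed sets force factors.** Let $\omega\in\mathbb T$ be one third of a turn. For $a\in\{0,1,-1\}$, let $C_a=\langle(\gamma^{-a},\omega)\rangle$. Let $F\subseteq X$ be $G$-invariant and fixed pointwise by $C_a$.

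(i) *If $a=\pm1$ and $F$ is $(2m-3)$-acyclic, then $(u+ac)^m$ divides $P$.*

Indeed, $G=C_a\times\mathbb T$, so $H_G^*(F)=H^*(B\Gamma)\otimes H_{\mathbb T}^*(F)$. In this decomposition, $u+ac$ is the image of a generator of $H^2(B\mathbb T)$. Its powers up to $m-1$ are nonzero by acyclicity. Now expand $P$ in $u$ and $u+ac$.

(ii) *If $a=0$ and $\xi^\varepsilon u^{m-1}\ne0$ in $H_\Gamma^*(F)$, then $u^m$ divides $P$.*

To see this, restrict (6) to $H^*_{\Gamma\times C_0}(F)=H_\Gamma^*(F)\otimes H^*(BC_0)$ and compare powers of $c$.

**Step 3: the case $3\nmid h$.** For each sign, the loops
$$\sigma(x)(i)=\psi(x)\pm i,\qquad\psi\in Z,$$
form a $G$-invariant copy of $Z$ in $X$. On this copy, $\gamma$ adds $\pm1$ and $\omega$ adds $h$. So one copy is fixed by $C_1$ and the other by $C_{-1}$.

Lemma 10 and (i) give $\deg P\ge2\lfloor h/3\rfloor+2$. For $h=6j+1,\ 6j+2,\ 6j+4,\ 6j+5$, this bound is
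$$4j+2,\quad4j+2,\quad4j+4,\quad4j+4.$$
The degrees in (6) are $3j+1,\ 3j+1,\ 3j+2,\ 3j+3$ respectively. This is a contradiction.

**Step 4: the case $h=3\ell$ with $\ell$ odd.** We use induction on $h$. Here $\varepsilon=1$ and $\deg P=(3\ell-1)/2$. The fixed set $F_a$ of $C_a$ in $X$ is given by $\sigma(x+\frac13)=\gamma^a\sigma(x)$.

For $a=\pm1$, the three variations are equal. After rescaling time, $F_a$ is therefore the space $L(\ell)$ of Lemma 12, with $\kappa=\gamma^a$. For $\ell\ge3$, that lemma shows that $F_a$ is $(\ell-2)$-acyclic. For $\ell=1$ it is nonempty, because $\sigma(i)=ai$ satisfies $\gamma^a\sigma=\sigma+1$.

By (i), $(u^2-c^2)^{(\ell+1)/2}$ divides $P$. This is already a contradiction when $\ell=1$.

Let $\ell\ge3$. After rescaling, $F_0=X_{h'}$ with $h'=3\lfloor\ell/3\rfloor$. We claim that $\alpha_{\ell-2}\ne0$ in $H^*_\Gamma(X_{h'})$.

If $h'=\ell-2$, this is the induction hypothesis. Otherwise $h'\ge\ell-1$. Formula (3), read modulo $3$, gives a $\Gamma$-map $K(3,h')\to X_{h'}$. Its domain is $(h'-2)$-connected, so $\alpha_j\ne0$ for all $j\le h'-1$. This proves the claim.

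By (ii), $u^{(\ell-1)/2}$ also divides $P$. Therefore
$$\deg P\ge(\ell+1)+\frac{\ell-1}2=\frac{3\ell+1}2,$$
a contradiction. This proves Proposition 9 and completes the proofs of Theorems 1 and 3. ∎

## References

[ADŁ] N. Alon, L. Drewnowski, T. Łuczak, *Stable Kneser hypergraphs and ideals in ℕ with the Nikodým property*, Proc. Amer. Math. Soc. 137 (2009).

[AFL] N. Alon, P. Frankl, L. Lovász, *The chromatic number of Kneser hypergraphs*, Trans. Amer. Math. Soc. 298 (1986).

[C] P.-A. Chen, *On the multichromatic number of s-stable Kneser graphs*, J. Graph Theory 79 (2015).

[CPZ] W.-C. Chen, A. Parker, S. Zerbib, *The chromatic number of 3-stable Kneser graphs*, arXiv:2607.12912 (2026).

[D] H. R. Daneshpajouh, *On the chromatic number of stable Kneser hypergraphs: verifying the conjecture for new families*, arXiv:2509.22026 (2025).

[DMM] H. R. Daneshpajouh, F. Meunier, G. Mizrahi, *Colorings of complements of line graphs*, J. Graph Theory 98 (2021).

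[DO] H. R. Daneshpajouh, J. Osztényi, *On the neighborhood complex of $\vec s$-stable Kneser graphs*, Discrete Math. 344 (2021).

[F] F. Frick, *Chromatic numbers of stable Kneser hypergraphs via topological Tverberg-type theorems*, Int. Math. Res. Not. (2020); arXiv:1710.09434.

[HW] R. Hepworth, S. Willerton, *Categorifying the magnitude of a graph*, Homology Homotopy Appl. 19 (2017).

[Ja] A. Jafari, *On the chromatic number of almost stable general Kneser hypergraphs*, arXiv:2009.10676 (2020).

[Jo] J. Jonsson, *On the chromatic number of certain stable Kneser graphs*, manuscript (2012), as cited in [CPZ].

[M] F. Meunier, *The chromatic number of almost stable Kneser hypergraphs*, J. Combin. Theory Ser. A 118 (2011).

[MZ] J. Matoušek, G. M. Ziegler, *Topological lower bounds for the chromatic number: a hierarchy*, Jahresber. Deutsch. Math.-Verein. 106 (2004).

[S] A. Schrijver, *Vertex-critical subgraphs of Kneser graphs*, Nieuw Arch. Wisk. 26 (1978).

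[T] J. Tate, *Homology of Noetherian rings and local rings*, Illinois J. Math. 1 (1957).

[V] A. Yu. Volovikov, *On a topological generalization of the Tverberg theorem*, Math. Notes 59 (1996).

[Z] G. M. Ziegler, *Generalized Kneser coloring theorems with combinatorial proofs*, Invent. Math. 147 (2002).
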